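\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rbar}{\overline r}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
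\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}

\title[Algebraic families for mod $p$ cohomology]{Algebraic families for the mod $p$ cohomology of unitary groups: the unobstructed case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi(\rbar)$ be the representation of $\prod_{v|p}\GL_n(F^+_v)$ on the mod $p$ automorphic forms of a definite unitary group with Galois representation $\rbar$. We assume the Taylor--Wiles hypotheses, and that the local lifting problems of $\rbar$ are unobstructed. We prove that $\pi(\rbar)$ is the closed fibre of a faithfully flat family of admissible \emph{smooth} representations over a versal ring of the reduced Emerton--Gee stack, and over all its nilpotent thickenings. The rank $n$ and the ramification at $p$ are arbitrary. It follows that a Hecke eigenspace of the patched module over a local field of characteristic $p$ has dense smooth vectors if its parameter lies on that stack, and has none otherwise. It also follows that, away from $\GL_2(\Q_p)$, the representation $\pi(\rbar)$ is determined by the part of the family with reducible parameters.
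\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and $K$ a finite extension of $\Q_p$. The mod $p$ local Langlands correspondence for $\GL_2(\Q_p)$ rests on a classification of the irreducible smooth representations \cite{Br}. For other groups $\GL_n(K)$ there are far too many such representations \cite{BP}. Following \cite{BDJ}, one studies instead the representations $\pi(\rbar)$ cut out in mod $p$ cohomology by a global Galois representation $\rbar$.

For $n=2$, $K$ unramified and $\rbar$ generic at $p$, the invariants of $\pi(\rbar)$ under the first congruence subgroup were found by Hu--Wang \cite{HW1}, Le--Morra--Schraen \cite{LMS} and Le \cite{Le}. Its Gelfand--Kirillov dimension was then computed in \cite{BHHMS} and \cite{HW2}. For $n=2$ and general $K$, the dimension and the finiteness of the length are due to Sorgdrager, Zhao and Dotto--Le--Le Hung--Morra (\cite{So1}, \cite{So2}, \cite{Zh}, \cite{DLLM}). For $n=3$ see \cite{LLM}.

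These results treat one residual representation at a time. One expects more: the $\pi(\rbar)$ should be the fibres of an algebraic family of smooth representations over the moduli space of local parameters. At places not dividing $p$ this is the local Langlands correspondence in families (\cite{EH}, \cite{HM}). At $p$ the moduli space is the Emerton--Gee stack $\cX$ of \'etale $(\varphi,\Gamma)$-modules \cite{EG}, and the expectation is part of the categorical programme of Emerton, Gee and Hellmann \cite{EGH}. On $\cX$ an irreducible Galois representation is a limit of reducible objects, so such a family ties the irreducible case to the reducible one. For $\GL_2(\Q_p)$ it comes from Colmez's construction, see \cite{DEG}. We know of no other case with $n\geq2$ in the literature.

In this paper we obtain the family over a versal ring of $\cX$, for all $n$ and with no restriction on ramification. Let $F/F^+$ be a CM extension in which the places above $p$ split. Fix a definite unitary group of rank $n$ over $F^+$ and a tame level. Put
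\[
G=\prod_{v|p}\GL_n(F_v^+),\qquad g=[F^+:\Q]\,\frac{n(n-1)}2 .
\]
Let $\pi(\rbar)$ be the representation of $G$ on the Hecke eigenspace of an automorphic $\rbar:\Gal(\overline F/F)\to\GL_n(\F)$, where $\F$ is a finite field of characteristic $p$. Patching (\cite{CEGGPS}, \cite{BHS}) gives a power series ring $R_\infty$ over the local lifting rings of $\rbar$, and an $R_\infty[G]$-module $M_\infty$ whose closed fibre is dual to $\pi(\rbar)$. For an $R_\infty$-module $N$, with no topology, we set
\[
\Pi(N):=\Hom_{R_\infty}(M_\infty,N)^{\mathrm{sm}},
\]
the space of homomorphisms fixed by some open subgroup of $G$. Thus $\Pi(\F)=\pi(\rbar)$.

Let $I\subset R_\infty$ be the radical ideal defining the pull-back of the reduced Emerton--Gee stacks at the places above $p$. Its zero set is the union of the special fibres of the regular crystalline lifting spaces, see \S\ref{sub-patched}.

\begin{theorem}\label{thm-main}
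Suppose that $\rbar$ satisfies the Taylor--Wiles hypotheses and is locally unobstructed (Assumptions I and II in \S\ref{sub-forms}). Let $A$ be any Noetherian $R_\infty$-algebra in which $I$ is nilpotent.

(i) $\Pi(A)$ is an admissible smooth representation of $G$, and it is faithfully flat over $A$.

(ii) For every $A$-module $N$, the natural map $\Pi(A)\otimes_AN\to\Pi(N)$ is bijective. In particular $\Pi(R_\infty/I^k)\otimes_{R_\infty}\F=\pi(\rbar)$ for all $k\geq1$.

(iii) If $A$ is a field, then $\Pi(A)$ has Gelfand--Kirillov dimension $g$ and its dual is Cohen--Macaulay.
\end{theorem}

So every vector of $\pi(\rbar)$, of any level, spreads out to a vector of finite level over the whole of $\Spec R_\infty/I^k$. We give two consequences. Let $k/\F$ be finite and let $y:R_\infty\to k[\![t]\!]$ be a local homomorphism of algebras over the coefficient ring. The eigenspace of $y$ is the Banach representation $\Pi_y=\Hom^{\rm cont}_{R_\infty}(M_\infty,k[\![t]\!])[1/t]$.

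\begin{corollary}\label{cor-density}
The following are equivalent:

(a) $y(I)=0$;

(b) $\Pi_y$ has a non-zero smooth vector;

(c) $\Pi_y$ is non-zero and its smooth vectors are dense.

\noindent If they hold, then $\pi(\rbar)\otimes_\F k$ is the reduction modulo $t$ of an invariant lattice in the admissible smooth representation $\Pi_y^{\rm sm}$.
\end{corollary}

This is an analogue in characteristic $p$ of the expected relation between de Rham parameters and locally algebraic vectors.

\begin{corollary}\label{cor-hartogs}
Let $R_\infty/I\to A$ be a local homomorphism to a normal Noetherian local domain with residue field $k$. Let $\mathcal U\subset\Spec A$ be open, with complement of codimension at least $2$, and let $\mathcal P$ be the quasi-coherent sheaf attached to $\Pi(A)$. Then
\[
\pi(\rbar)\otimes_\F k\cong\Gamma(\mathcal U,\mathcal P)\otimes_Ak .
\]
\end{corollary}

If $n\geq2$ and no factor of $G$ is $\GL_2(\Q_p)$, one can choose $\mathcal U$ so that all its points have reducible parameters, even when $\rbar$ is irreducible at every place above $p$ (Remark \ref{rem-reducible}).

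\begin{remark}
We do not prove that $\pi(\rbar)$ depends only on the restriction of $\rbar$ at $p$; see \cite{BHHKMSS} for that question. Corollary \ref{cor-hartogs} only reduces it to the same question for families with reducible parameters. We also leave aside the obstructed case.
\end{remark}

\begin{remark}
One step of the proof is that $M_\infty$ is flat over $R_\infty$ (Corollary \ref{cor-flat}). This alone gives no smooth vectors. For example, let a generator of $\Z_p$ act on the free module $\F[\![t]\!]$ by $1+t$. Then $\Pi(\F)\neq0$ while $\Pi(\F[\![t]\!])=0$. By Corollary \ref{cor-density}, $M_\infty$ itself behaves in this way along every curve in characteristic $p$ which leaves $V(I)$.
\end{remark}

Here is the idea of the proof. We express the higher derived functors of $\Pi$ through local cohomology along the augmentation ideal of an Iwasawa algebra. Local cohomology vanishes above the dimension of the fibre cone, that is, of the closed fibre of the graded module of the family. This cone can be larger than the graded module of the closed fibre, as it is in the example above. Over $V(I)$ we show that it has dimension at most $g$. The reason is that $V(I)$ lifts to characteristic zero with constant infinitesimal character. The Casimir relations can then be used at points arbitrarily near the boundary of the deformation space.

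Several ingredients come from earlier work. The infinitesimal character of $M_\infty$ is due to Dospinescu, Pa\v sk\=unas and Schraen \cite{DPS}. The idea of taking symbols of Casimir elements for a filtration of Iwahori type, and transporting them to the special fibre, is Sorgdrager's \cite{So1}. He treats $\GL_2$, and applies it to mod $p$ Hecke eigenspaces in \cite{So2} (see the account in \cite{DLLM}). Our \S\ref{sub-symbols} extends his computation to $\GL_n$. Lemma \ref{lem-nilp} is a form of the isotropy of the global nilpotent cone (\cite{La}, \cite{Gi}). The estimates in \S\ref{sub-sen} adapt those of Tate \cite{Ta} and Cherbonnier--Colmez \cite{CC}. The passage from a dimension bound to flatness is due to Gee and Newton \cite{GN}.

Section 2 is purely local and ends with a criterion, Theorem \ref{thm-local}. In Section 3 we check that $M_\infty$ satisfies it and deduce the statements above.

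Throughout, $E$ is a sufficiently large finite extension of $\Q_p$, with ring of integers $\cO$, uniformiser $\varpi$ and residue field $\F$. Valuations are normalised by $v(p)=1$.

\section{Local input}

In this section $K=\prod K_v$ is a finite product of finite extensions of $\Q_p$, all of whose embeddings in $\overline\Q_p$ land in $E$. Put $G=\GL_n(K)$, $G_0=\GL_n(\cO_K)$ and
\[
D=n^2[K:\Q_p],\qquad g=[K:\Q_p]\,\frac{n(n-1)}2,\qquad \ell=D-g .
\]
Let $\mathfrak A\subset M_n(\cO_K)$ be the order of matrices which are upper triangular modulo the radical of $\cO_K$. The group $H=1+p^2\mathfrak A$ is uniform of dimension $D$, and $H_m:=H^{p^m}=1+p^{m+2}\mathfrak A$. Let $Z(\fg)$ be the centre of the enveloping algebra of $\fg=M_n(K)\otimes_{\Q_p}E$.

Let $R=\cO[\![u_1,\dots,u_s]\!]$, with maximal ideal $\fm$ and rigid generic fibre $\fX$, and put $\Lambda=R[\![H]\!]$. We suppose given continuous representations $\rho_v:\Gal(\overline K_v/K_v)\to\GL_n(R)$. The \emph{Sen weights} of $x\in\fX(\overline\Q_p)$ are those of the specialisations of the $\rho_v$ at $x$, labelled by embeddings. We write $D(H,E)$ for the distribution algebra of $H$.

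\begin{definition}\label{def-family}
A \emph{Sen family} is a non-zero finitely generated $R[\![G_0]\!]$-module $M$, with a compatible $R$-linear action of $G$, such that:

(a) $M$ is Cohen--Macaulay of projective dimension $\ell$ over $\Lambda$;

(b) for each $Z\in Z(\fg)$ of order at most $k$, there is $\chi(Z)\in\cO(\fX)$ such that $Z-\chi(Z)$ kills $(\cO(\fX)\widehat\otimes_ED(H,E))\otimes_\Lambda M$, and $\chi(Z)(x)$ is a fixed polynomial of degree at most $k$ in the Sen weights of $x$.
\end{definition}

We fix a Sen family $M$. For an $R$-module $N$ we put
\[
\Pi(N)=\Hom_R(M,N)^{\rm sm}=\varinjlim_m\Hom_R(M_{H_m},N),
\]
where the coinvariants $M_{H_m}$ are finitely generated over $R$.

\subsection{Filtrations}

We choose a $\Z_p$-basis $X_1,\dots,X_D$ of $p^2\mathfrak A$, one factor of $K$ at a time. For a factor with ramification index $e$ and uniformiser $\varpi_K$, let $(\zeta_a)$ be a $\Z_p$-basis of the integers of its maximal unramified subfield. We take the elements
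\[
p^2\zeta_a\varpi_K^iE_{rr'},\qquad
0\leq i<e\ \text{ if } r\leq r',\qquad 0<i\leq e\ \text{ if } r>r',
\]
where $E_{rr'}$ is an elementary matrix. We give this element the weight
\[
\theta+\frac{ni+r'-r}{ne}\in[\theta,\theta+1).
\]
Here $\theta$ is rational and slightly larger than $1/(p-1)$, so that the weight $\omega_j$ of $X_j$ satisfies
\begin{equation}\label{eq-weights}
\frac1{p-1}<\omega_j<\frac p{p-1}\qquad(1\leq j\leq D).
\end{equation}

Put $h_j=\exp X_j$ and $b_j=h_j-1$. For $\beta\in\mathbb N^D$, write $b^\beta=b_1^{\beta_1}\cdots b_D^{\beta_D}$ and $\omega(\beta)=\sum\beta_j\omega_j$. Each element of $\Lambda$ is uniquely a series $\sum c_{\alpha\beta}u^\alpha b^\beta$ with $c_{\alpha\beta}\in\cO$, see \cite[Ch. 7]{DDMS}. We use three decreasing filtrations. Let $\lambda>0$ be rational.
\begin{enumerate}
\item[--] For a commutative $\F_p$-algebra $A$, the \emph{$\omega$-filtration} on $A[\![H]\!]=\varprojlim A[H/H_m]$ gives $Ab^\beta$ the weight $\omega(\beta)$.
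\item[--] The \emph{$\lambda$-filtration} on $\Lambda/\varpi$ gives $u^\alpha b^\beta$ the weight $\lambda|\alpha|+\omega(\beta)$.
\item[--] For an integer $m\geq0$, let $\Lambda_{m,\lambda}$ be the completion of $\Lambda[1/p]$ for
\[
v_{m,\lambda}\Bigl(\sum c_{\alpha\beta}u^\alpha b^\beta\Bigr)=\min\bigl(v(c_{\alpha\beta})+p^{-m}(\lambda|\alpha|+\omega(\beta))\bigr).
\]
\end{enumerate}

\begin{lemma}\label{lem-graded}
These filtrations are multiplicative, the last one for $m$ large. The graded rings are the commutative rings
\[
A[x],\qquad\F[u,x],\qquad\F[P^{\pm1}][u,x],
\]
where $x=(x_1,\dots,x_D)$, $x_j$ is the symbol of $b_j$, and $P$ is the symbol of $\varpi$.
\end{lemma}

\begin{proof}
In the first case it is enough to treat $A=\F_p$. In each case, working in $\F_p[\![H]\!]$, $\Lambda/\varpi$ or $\Lambda$, let $\Fil^t$ be the closed span of all words of weight $\geq t$ in the generators, ordered or not. This filtration is multiplicative and defines the profinite topology.

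Commutators in $H$ lie in $H^{p^2}$. So $b_ib_j-b_jb_i$ lies in the closed ideal generated by the elements $h_k^{p^2}-1\equiv b_k^{p^2}\pmod p$. By \eqref{eq-weights} we have $p^2\omega_k>\omega_i+\omega_j$, and $v(p)>p^{-m}(\omega_i+\omega_j)$ for $m$ large. Hence a word is congruent to the corresponding ordered monomial modulo terms of higher weight. By successive approximation, $\Fil^t$ consists of the series in ordered monomials of weight $\geq t$. The lemma now follows from the uniqueness of such expansions.
\end{proof}

We use the standard facts on complete filtered rings with Noetherian graded ring \cite{LvO}. Finitely generated modules have good filtrations, and these induce good filtrations on subquotients. A resolution of $\gr N$ by finite graded free modules lifts to a resolution of $N$ by finite filtered free modules. All our filtrations are indexed by discrete subgroups of $\Q$.

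\begin{lemma}\label{lem-strict}
Let $Q_2\to Q_1\xrightarrow{d}Q_0$ be a complex of finite filtered free modules whose graded complex is exact at $\gr Q_1$. Then $\gr(\mathrm{coker}\,d)=\mathrm{coker}(\gr d)$ for the quotient filtration.
\end{lemma}

\begin{proof}
Suppose that $dq\in\Fil^tQ_0$ and that $q$ has degree less than $t$. The symbol of $q$ is killed by $\gr d$, so we can raise the degree of $q$ by subtracting an element of the image of $Q_2$. After finitely many steps $q\in\Fil^tQ_1$. Thus $d$ is strict, which is the assertion.
\end{proof}

\subsection{An auxiliary lemma}

\begin{lemma}\label{lem-nilp}
Let $k$ be an algebraically closed field and $e\geq1$. Consider the variety of matrices $\xi(T)=\sum_{i=0}^e\xi_iT^i\in M_n(k[T])$ such that $\xi_0$ is upper triangular, $\xi_e$ is strictly lower triangular, and $\xi(T)$ is nilpotent. Its dimension is at most $en(n-1)/2$.
\end{lemma}

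\begin{proof}
Let $\Omega$ be the function field of an irreducible component, and let $\xi\in M_n(\Omega[T])$ be its generic point. Note that $\xi_0$ is strictly upper triangular. Choose distinct $a_1,\dots,a_e\in k^\times$ and put
\[
\Phi=\frac{\xi(T)\,dT}{T\prod_i(T-a_i)} .
\]
This form has at most simple poles, at $0,\infty,a_1,\dots,a_e$. Let $A_a$ be its residue at $a$. Then $A_0$ is strictly upper triangular, $A_\infty$ is strictly lower triangular, and $\sum_aA_a=0$. So $A_{a_1},\dots,A_{a_e}$ determine $A_0$, $A_\infty$ and $\xi$, and their entries generate $\Omega$ over $k$.

Let $B\subset\GL_n$ be the upper triangular subgroup and $\mathcal B=\GL_n/B$. Since $\xi$ is nilpotent, it is strictly triangular with respect to some flag over $\Omega(T)$. This flag extends to a morphism $\mathbb P^1_\Omega\to\mathcal B$. Zariski locally it is given by an invertible matrix $Y$ of regular functions with $Y^{-1}\xi Y$ strictly upper triangular.

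Let $\partial\in\Der_k(\Omega)$, and extend it by $\partial T=0$. The form $\tr(\Phi\,\partial(Y)Y^{-1})$ does not change when $Y$ is multiplied on the right by a section of $B$. It is therefore a rational form on $\mathbb P^1_\Omega$, with at most simple poles at our marked points and no others. Its residue at $a$ is
\[
\vartheta_a(\partial)=\tr\bigl(A_a\,\partial(Y_a)Y_a^{-1}\bigr),\qquad Y_a=Y(a),
\]
which depends only on $A_a$ and $Y_aB$. By the Bruhat decomposition we may take $Y_0=bw$, with $b\in B(\Omega)$ and $w$ a permutation matrix. Then $\vartheta_0(\partial)=\tr(A_0\,\partial(b)b^{-1})=0$. The opposite Borel subgroup gives $\vartheta_\infty=0$ in the same way. The residue theorem now gives $\sum_{i=1}^e\vartheta_{a_i}=0$ in $\Omega^1_{\Omega/k}$.

The pairs $(A_{a_i},Y_{a_i}B)$ define an $\Omega$-point of $(T^*\mathcal B)^e$, and $\sum\vartheta_{a_i}$ is the pull-back of the Liouville form. So the pull-back of the symplectic form vanishes too. The map from $\Der_k(\Omega)$ to the tangent space at this point thus has isotropic image. It is injective because the $A_{a_i}$ generate $\Omega$. Hence $\mathrm{trdeg}_k\Omega=\dim_\Omega\Der_k(\Omega)\leq e\dim\mathcal B$.
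\end{proof}

\subsection{Symbols of Casimir elements}\label{sub-symbols}

We have $\fg=\bigoplus_\sigma M_n(E)$, where $\sigma$ runs over the $\Q_p$-algebra maps $K\to E$. Let $E^\sigma_{rr'}$ be the elementary matrices of the summand $\sigma$. For $1\leq k\leq n$, let $c_k$ denote the sum of the principal $k\times k$ minors of a matrix. Let $C_{\sigma,k}\in Z(\fg)$ be the symmetrisation of $c_k((E^\sigma_{rr'})_{r,r'})$. The enveloping algebra maps to $\Lambda_{m,\lambda}$ by $X_j\mapsto\log(1+b_j)$, and $Z(\fg)$ maps to the centre.

\begin{lemma}\label{lem-symbol}
There are constants $\kappa_\sigma$ such that the following hold for all large $m$ and all $\lambda$.

(i) $v_{m,\lambda}(C_{\sigma,k})=k(\kappa_\sigma-m)$.

(ii) Write the symbols of the $C_{\sigma,k}$ as Laurent polynomials in $P$ over $\F[x]$. Their coefficients define a closed subset of $\Spec\F[x]$ of dimension at most $g$.
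\end{lemma}

\begin{proof}
The term $b_j^{p^a}/p^a$ has valuation $p^{a-m}\omega_j-a$. By \eqref{eq-weights} this convex function of the integer $a$ has its unique minimum at $a=m$. So $X_j$ has valuation $\omega_j-m$, and the same symbol as $(-1)^{p^m-1}p^{-m}b_j^{p^m}$.

We work in the factor of $K$ through which $\sigma$ factors. If $\epsilon$ runs through a $\Q_p$-basis of it and $(\epsilon^*)$ is the dual basis for the trace, then
\[
E^\sigma_{rr'}=\sum_\epsilon\sigma(\epsilon^*)\cdot(\epsilon E_{rr'}).
\]
Let $f$ be the Eisenstein polynomial of $\varpi_K$ over the maximal unramified subfield, and write $f(T)/(T-\varpi_K)=\sum f_iT^i$. The basis dual to $1,\dots,\varpi_K^{e-1}$ over that subfield is $(f_i/f'(\varpi_K))$, and $f_i\in\varpi_K^{e-1-i}(1+\varpi_K\cO_K)$. So with $\Delta=\varpi_K^{e-1}/f'(\varpi_K)$ we get
\[
(p^2\zeta_a\varpi_K^i)^*\in p^{-2}\Delta\,\zeta_a^*\,\varpi_K^{-i}(1+\varpi_K\cO_K).
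\]
The same formula follows for the range $0<i\leq e$.

All terms in the sum for $E^\sigma_{rr'}$ therefore have the same valuation $\kappa_\sigma-m+(r'-r)/ne$, where $\kappa_\sigma=\theta-2+v(\Delta)$. Let $z$ be the symbol of $\sigma(\varpi_K)$, which is a non-zero multiple of a positive power of $P$. Up to a unit independent of $(r,r')$, the symbol of $E^\sigma_{rr'}$ is the $(r,r')$ entry of $\xi^\sigma(z^{-1})$, where
\[
\xi^\sigma(T)_{rr'}=\sum_i\Bigl(\sum_a\overline{\sigma(\zeta_a^*)}\;x_{r,r',i,a}^{p^m}\Bigr)T^i .
\]
Each monomial of a principal $k\times k$ minor has valuation $k(\kappa_\sigma-m)$. The terms of lower order in $C_{\sigma,k}$ have valuation at least $-(k-1)m-O(1)$, and are negligible for $m$ large. So the symbol of $C_{\sigma,k}$ is a unit times the non-zero element $c_k(\xi^\sigma(z^{-1}))$. This proves (i).

At a common zero of the coefficients, every $\xi^\sigma(T)$ is nilpotent, and it has the shape required in Lemma \ref{lem-nilp}. Choose one $\sigma$ above each embedding of each residue field. The map $x\mapsto(\xi^\sigma)_\sigma$ is then a power of Frobenius followed by a linear isomorphism. Part (ii) follows by adding up the bounds of Lemma \ref{lem-nilp}.
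\end{proof}

\begin{proposition}\label{prop-bound}
Let $N$ be a finitely generated $\Lambda$-module without $\varpi$-torsion, and let $\lambda>0$ be rational. Suppose that there are $f_{\sigma,k}\in\cO(\fX)$ such that, for all large $m$,

(a) some power of each $C_{\sigma,k}-f_{\sigma,k}$ kills $\Lambda_{m,\lambda}\otimes_\Lambda N$;

(b) $v_{m,\lambda}(f_{\sigma,k})>k(\kappa_\sigma-m)$.

\noindent Then for any good $\lambda$-filtration on $\overline N=N/\varpi$, the $\F[x]$-module $\gr\overline N/(u)\gr\overline N$ has dimension at most $g$.
\end{proposition}

\begin{proof}
Choose an exact sequence $\overline Q_2\to\overline Q_1\to\overline Q_0\to\overline N\to0$, with $\overline Q_i$ finite filtered free, which stays exact after applying $\gr$. As $N$ has no $\varpi$-torsion, it lifts to an exact sequence $Q_2\to Q_1\to Q_0\to N\to0$ with $Q_i$ free over $\Lambda$.

Give a basis vector of degree $a$ the valuation $ap^{-m}$. For $m$ large, $v(\varpi)$ exceeds all differences of these valuations. Then $\Lambda_{m,\lambda}\otimes Q_\bullet$ is a filtered complex, with graded complex $\F[P^{\pm1}]\otimes_\F\gr\overline Q_\bullet$. Lemma \ref{lem-strict} gives
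\[
\gr(\Lambda_{m,\lambda}\otimes_\Lambda N)=\F[P^{\pm1}]\otimes_\F\gr\overline N .
\]
By (b), the elements $C_{\sigma,k}-f_{\sigma,k}$ and $C_{\sigma,k}$ have the same symbol. By (a), this symbol vanishes on $\mathbb G_m\times\Supp\gr\overline N$. So all its coefficients vanish on $\Supp\gr\overline N$, and we apply Lemma \ref{lem-symbol}(ii).
\end{proof}

\subsection{The growth of Sen weights}\label{sub-sen}

Let $L/\Q_p$ be finite. Put $L_j=L(\mu_{p^j})$, $L_\infty=\bigcup L_j$ and $e_j=(p-1)p^{j-1}$.

\begin{lemma}\label{lem-tate}
There are constants $c\geq1$ and $j_0$, and a topological generator $\gamma$ of an open subgroup of $\Gal(L_\infty/L)$, such that for $j\geq j_0$:

(i) $v((\gamma-1)y)\geq v(y)+p^{-j}$ for $y\in L_j$;

(ii) each $y\in\widehat L_\infty$ can be written $y=y'+(\gamma-1)y''$, with $y'\in L_j$, $y''\in\widehat L_\infty$ and $v(y'),v(y'')\geq v(y)-cp^{-j}$.
\end{lemma}

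\begin{proof}
For $a$ large, $L_\infty/L_a$ is totally ramified with Galois group $1+p^a\Z_p$. By \cite[\S3.1]{Ta} there is a constant $c_0$ such that the different satisfies $v(\fd_{L_{a+1}/L_a})\geq1-c_0p^{-a}$ for all large $a$. Fix a large $a\geq2$ with $p^a-c_0-1>p^{a-1}$, and let $\gamma$ correspond to $1+p^a$.

Let $j>a$ and let $\pi_j$ be a uniformiser of $L_j$. The number $v(\fd_{L_{a+1}/L_a})$ is the sum of $v(\tau\pi_j-\pi_j)$ over the $e_j/p^a$ generators $\tau$ of $\Gal(L_j/L_a)$, and these terms are all equal. As $v(\pi_j)\leq1/e_j$, we get $v(\gamma\pi_j/\pi_j-1)\geq(p^a-c_0-1)/e_j$. Hence
\begin{equation}\label{eq-gamma}
v((\gamma-1)y)>v(y)+p^{a-1}/e_j\qquad(y\in L_j^\times).
\end{equation}
This proves (i).

Now let $j>a+1$, and let $\zeta$ be a primitive $p^j$-th root of unity. Write $y\in L_j$ as $\sum_{i=0}^{p-1}\zeta^iy_i$, where $y_i=p^{-1}\mathrm{Tr}_{L_j/L_{j-1}}(\zeta^{-i}y)$. The bound on the different gives
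\[
v(y_i)\geq v(y)-c_0p^{1-j}-1/e_{j-1}.
\]
For $0<i<p$ and $w\in L_{j-1}$ we have
\[
(\gamma-1)(\zeta^iw)=\zeta^i\bigl((\zeta^{ip^a}-1)w+\zeta^{ip^a}(\gamma-1)w\bigr).
\]
The first term in brackets has valuation $v(w)+p^a/e_j$. By \eqref{eq-gamma} for $L_{j-1}$, the second has larger valuation. So $\gamma-1$ is bijective on $\zeta^iL_{j-1}$ and raises valuations by exactly $p^a/e_j$.

Thus $y=y_0+(\gamma-1)y''$ with $y_0\in L_{j-1}$, and the loss of valuation is $O(p^{-j})$. Descending one level at a time and summing a geometric series gives (ii) for $y\in L_\infty$. A general $y$ is a convergent sum of elements of $L_\infty$ of valuation at least $v(y)$.
\end{proof}

\begin{proposition}\label{prop-sen}
There is a constant $c(L)$ with the following property. Let $E'/\Q_p$ be finite and $0<\varepsilon\leq1$. Let $\rho:\Gal(\overline L/L)\to\GL_n(E')$ be continuous, with $v(\rho(\tau)-1)\geq\varepsilon$ for all $\tau$. Then every Sen weight of $\rho$ has absolute value at most $c(L)/\varepsilon$.
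\end{proposition}

\begin{proof}
Choose an orthogonal $\Q_p$-basis $(a_i)$ of $E'$, and put $v(\sum a_i\otimes y_i)=\min(v(a_i)+v(y_i))$ on $E'\otimes_{\Q_p}\Cp$. This defines a submultiplicative, Galois invariant norm. Lemma \ref{lem-tate} extends to it one coordinate at a time.

We first descend to $\widehat L_\infty$, as in \cite[\S3.2]{BC}. Let $\mathcal H=\Gal(\overline L/L_\infty)$, and let $(U_\tau)$ be a continuous cocycle on $\mathcal H$ with $v(U_\tau-1)\geq w\geq\varepsilon$. Choose an open normal subgroup $\mathcal H'$ on which $v(U_\tau-1)\geq w+1$. By \cite[\S3.2]{Ta} there is $\alpha\in\Cp^{\mathcal H'}$ of trace $1$ to $\widehat L_\infty$, with $v(\alpha)\geq-\varepsilon/2$. Put $Y=\sum\tau(\alpha)U_\tau$, summed over representatives of $\mathcal H/\mathcal H'$. Then $v(Y-1)\geq w-\varepsilon/2$, and $v(Y^{-1}U_\tau\tau(Y)-1)\geq w+1/2$ on $\mathcal H$.

Iterating from $U_\tau=\rho(\tau)$, we find a basis of $\rho\otimes_{\Q_p}\Cp$ fixed by $\mathcal H$. In this basis the matrix $U\in\GL_n(E'\otimes\widehat L_\infty)$ of $\gamma$ satisfies $v(U-1)\geq\varepsilon/2$.

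Put $\delta=\varepsilon/8$, and let $j\geq j_0$ be minimal with $cp^{-j}\leq\delta$. Then $p^j=O(1/\varepsilon)$. Suppose that $U=U_0+U_1$, where $U_0$ has entries in $E'\otimes L_j$, $v(U_0-1)\geq3\delta$ and $v(U_1)\geq w\geq4\delta$. This holds at the start with $U_0=1$. By Lemma \ref{lem-tate}(ii), write $U_1=Y'-(\gamma-1)Y$, with $Y'$ over $E'\otimes L_j$ and $v(Y),v(Y')\geq w-\delta$. Then
\[
(1+Y)^{-1}U\gamma(1+Y)=(U_0+Y')+U_1',\qquad v(U_1')\geq w+2\delta .
\]
In the limit we obtain a basis in which $U$ has entries in $E'\otimes L_j$ and $v(U-1)\geq3\delta\geq p^{-j}$.

Let $W$ be the $(E'\otimes L_j)$-span of this basis. By Lemma \ref{lem-tate}(i), $\gamma-1$ raises valuations on $W$ by at least $p^{-j}$. So $\log\gamma$ has norm at most $\sup_{l\geq1}l\,p^{-l/p^j}\leq p^j$ on $W$. The Sen operator is a fixed multiple of $\log\gamma|_W$, and the result follows.
\end{proof}

We now apply miracle flatness \cite[Lem. A.16, Prop. A.30]{GN}: a Cohen--Macaulay $\Lambda$-module of codimension $\ell$ is flat over $R$ if its reduction modulo $\fm$ has codimension at least $\ell$ over $\F[\![H]\!]$. Over a field, the codimension is $D$ minus the Gelfand--Kirillov dimension. The latter can be computed with the $\omega$-filtration, which is linearly comparable with the filtration by powers of the augmentation ideal.

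\begin{corollary}\label{cor-flat}
$M$ is flat over $R$.
\end{corollary}

\begin{proof}
Let $\varepsilon=\lambda p^{-m}\leq v(\varpi)$. The restriction of $v_{m,\lambda}$ to $\cO(\fX)$ is the infimum of the valuation on the polydisc $v(u_i)\geq\varepsilon$. At each point of that polydisc, Proposition \ref{prop-sen} applies to $\rho_v$, with $L$ the splitting field of $\rho_v$ modulo $\fm$. Definition \ref{def-family}(b) then gives
\[
v_{m,\lambda}(\chi(C_{\sigma,k}))\geq-km+k\log_p\lambda-c',
\]
where $\log_p$ is the real logarithm to base $p$ and $c'$ is independent of $m$ and $\lambda$.

So for $\lambda$ large, Proposition \ref{prop-bound} applies to $N=M$ with $f_{\sigma,k}=\chi(C_{\sigma,k})$. Since $\gr(M/\fm M)$ is a quotient of $\gr\overline M/(u)\gr\overline M$, the module $M/\fm M$ has dimension at most $g$. That is, it has codimension at least $\ell$.
\end{proof}

\subsection{The fibre cone}

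\begin{definition}
A proper ideal $J\subset R$ has \emph{constant weights} if $R/J$ is flat over $\cO$ and all $\overline\Q_p$-points of $R/J$ have the same Sen weights. An $R$-module is \emph{bounded} if it is killed by a finite product of ideals $(J,\varpi)$, each $J$ having constant weights.
\end{definition}

Fix $J$ with constant weights. Put $A=R/(J,\varpi)$ and $M_A=M\otimes_RA$. Give $M_A$ a good $\omega$-filtration over $A[\![H]\!]$, and let $\mathcal L=\gr M_A$. This is a finitely generated graded $A[x]$-module. We stress that all of $A$ is in degree zero.

The proof of Corollary \ref{cor-flat} used a large value of $\lambda$. The next proof uses a very small one.

\begin{proposition}\label{prop-cone}
The $\F[x]$-module $\mathcal L\otimes_A\F$ has dimension at most $g$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor-flat}, $N=M/JM$ has no $\varpi$-torsion. The function $\chi(C_{\sigma,k})$ takes a single value $f_{\sigma,k}$ on the zero set of $J$. This value lies in $E$ by Galois invariance. By the Nullstellensatz on the closed polydisc $v(u_i)\geq\lambda p^{-m}$, some power of $\chi(C_{\sigma,k})-f_{\sigma,k}$ lies in $J\Lambda_{m,\lambda}$. So condition (a) of Proposition \ref{prop-bound} holds. Condition (b) holds for $m$ large because $f_{\sigma,k}$ is a constant. Thus Proposition \ref{prop-bound} applies to $\overline N=M_A$ for \emph{every} rational $\lambda>0$.

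Let $\mathcal L'$ be the graded module of $\mathcal L$ for the $(u)$-adic filtration. It is a finitely generated bigraded $\F[u,x]$-module, and $\mathcal L'/(u)\mathcal L'=\mathcal L\otimes_A\F$. It is enough to show that for small $\lambda$, $\mathcal L'$ is the graded module of a good $\lambda$-filtration on $M_A$.

Choose an exact sequence $Q_2'\to Q_1'\to Q_0'\to\mathcal L'\to0$ with $Q_i'$ finite bigraded free. Each graded piece of $\mathcal L$ is finite over the complete ring $\F[\![u]\!]$, so the sequence lifts to a graded one for $\mathcal L$ over $\F[\![u]\!][x]$. That sequence lifts in turn to an $\omega$-filtered exact sequence
\[
Q_2\to Q_1\to Q_0\to M_A\to0
\]
over $\Lambda/\varpi$.

Consider a matrix entry of $Q'_\bullet$, in a position whose $\omega$-degree is $a$ and whose $u$-degree is $a'$. The corresponding entry of $Q_\bullet$ involves only monomials $u^\alpha b^\beta$ such that
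\[
\omega(\beta)>a,\qquad\text{or}\qquad\omega(\beta)=a\ \text{ and }\ |\alpha|\geq a' .
\]
Those with $\omega(\beta)=a$ and $|\alpha|=a'$ make up the entry of $Q'_\bullet$. There are finitely many entries, and the $\omega(\beta)$ form a discrete set. So for $\lambda$ small, $\omega(\beta)>a$ implies $\omega(\beta)>a+\lambda a'$ for every entry.

Give a basis vector of bidegree $(a,a')$ the weight $a+\lambda a'$. Then $Q_\bullet$ is a $\lambda$-filtered complex whose graded complex is $Q'_\bullet$. Lemma \ref{lem-strict} finishes the proof.
\end{proof}

\begin{corollary}\label{cor-cd}
There are homogeneous $t_1,\dots,t_g\in A[x]$ of positive degree such that $\mathcal L/(t_1,\dots,t_g)\mathcal L$ vanishes in large degrees. If $\mathcal E$ is a finitely generated $A[x]$-module with $\Supp\mathcal E\subset\Supp\mathcal L$, then the local cohomology $H^i_{(x)}(\mathcal E)$ vanishes for $i>g$.
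\end{corollary}

\begin{proof}
By Proposition \ref{prop-cone}, there are $g$ homogeneous elements of positive degree in $\F[x]$ modulo which $\mathcal L\otimes_A\F$ has finite length. Lift them to $A[x]$ and apply Nakayama's lemma in each degree. This gives the first claim. The ideals $(x)$ and $(t_1,\dots,t_g)$ then define the same subset of $\Supp\mathcal E$. So $H^i_{(x)}(\mathcal E)$ is computed by a \v Cech complex on $g$ elements.
\end{proof}

\subsection{Smooth vectors}

For an $R$-module $N$ put $\cC(N)=\varinjlim_m\Hom_R(R[H/H_m],N)$. This is the $\Lambda$-module of locally constant functions $H\to N$. The $R$-module $\cC(R)$ is flat, and
\[
\cC(N)=\cC(R)\otimes_RN,\qquad\Pi(N)=\Hom_\Lambda(M,\cC(N)).
\]
By Definition \ref{def-family}(a), $M$ has a resolution $P_\bullet$ of length $\ell$ by finite free $\Lambda$-modules. Put $\cK^\bullet=\Hom_\Lambda(P_\bullet,\cC(R))$. This is a complex of flat $R$-modules in degrees $0,\dots,\ell$, and
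\begin{equation}\label{eq-H0}
\Pi(N)=H^0(\cK^\bullet\otimes_RN).
\end{equation}
We keep the notation $A=R/(J,\varpi)$.

\begin{lemma}\label{lem-tor}
Let $W$ be a finitely generated right $A[\![H]\!]$-module with a good $\omega$-filtration such that $\Supp\gr W\subset\Supp\mathcal L$. Then $\Tor_i^{A[\![H]\!]}(W,\cC(A))=0$ for $i<\ell$.
\end{lemma}

\begin{proof}
As $pA=0$, the kernels of $A[\![H]\!]\to A[H/H_m]$ are cofinal with the steps of the $\omega$-filtration. So $\cC(A)$ is the union of the submodules
\[
\Fil^{-t}\cC(A)=\Hom_A\bigl(A[\![H]\!]/\Fil^{>t},A\bigr).
\]
This filtration vanishes in positive degrees. Its graded module is the graded $A$-dual of $A[x]$, which is isomorphic to $H^D_{(x)}(A[x])$ up to a shift. The \v Cech complex on $x_1,\dots,x_D$ is a flat resolution of the latter module. Hence
\[
\Tor_i^{A[x]}(\gr W,\gr\cC(A))\cong H^{D-i}_{(x)}(\gr W).
\]
By Corollary \ref{cor-cd}, this is zero for $i<D-g=\ell$.

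Let $Q_\bullet$ be a resolution of $W$ by finite filtered free modules, lifting a resolution of $\gr W$. We have shown that the graded complex of $Q_\bullet\otimes\cC(A)$ is exact in degrees $i<\ell$. In these degrees we can therefore raise the filtration degree of any cycle by subtracting a boundary. The filtration on $Q_i\otimes\cC(A)$ is exhaustive and vanishes in large degrees. So the process reaches zero after finitely many steps.
\end{proof}

\begin{proposition}\label{prop-vanishing}
If $N$ is a bounded $R$-module, then $H^j(\cK^\bullet\otimes_RN)=0$ for $j>0$.
\end{proposition}

\begin{proof}
We first treat $N=A$. By Corollary \ref{cor-flat}, $P_\bullet\otimes_RA$ is a free resolution of $M_A$ over $A[\![H]\!]$. Let $P^*$ be its $A[\![H]\!]$-dual. Then $\cK^\bullet\otimes_RA=P^*\otimes_{A[\![H]\!]}\cC(A)$, and there is a spectral sequence
\[
\Tor_i^{A[\![H]\!]}(W^q,\cC(A))\ \Longrightarrow\ H^{q-i}(\cK^\bullet\otimes_RA),\qquad W^q=\Ext^q_{A[\![H]\!]}(M_A,A[\![H]\!]).
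\]
We have $W^q=0$ for $q>\ell$. Computing $W^q$ with a filtered resolution of $M_A$ gives it a good filtration for which $\gr W^q$ is a subquotient of $\Ext^q_{A[x]}(\mathcal L,A[x])$. So Lemma \ref{lem-tor} applies to $W^q$. The only non-zero terms thus have $q\leq\ell\leq i$, which proves the claim for $N=A$.

It follows that
\[
0\to\Pi(A)\to\cK^0\otimes_RA\to\cdots\to\cK^\ell\otimes_RA\to0
\]
is exact. By descending induction all its kernels are flat over $A$, so it stays exact after tensoring with any $A$-module. This proves the proposition for $A$-modules. A bounded module has a finite filtration whose graded pieces are of this kind, for various $J$, and the long exact sequence concludes.
\end{proof}

Recall that a smooth representation over a Noetherian ring is \emph{admissible} if its invariants under each compact open subgroup are finitely generated.

\begin{theorem}\label{thm-local}
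Let $M$ be a Sen family, and let $B$ be a non-zero Noetherian $R$-algebra which is bounded as an $R$-module.

(i) $\Pi(B)$ is an admissible smooth representation of $G$, faithfully flat over $B$.

(ii) $\Pi(B)\otimes_BN\to\Pi(N)$ is bijective for every $B$-module $N$.

(iii) If $B$ is a field, the dual of $\Pi(B)$ is a Cohen--Macaulay $B[\![H]\!]$-module of dimension $g$.
\end{theorem}

\begin{proof}
By \eqref{eq-H0} and Proposition \ref{prop-vanishing}, the functor $\Pi$ is exact on $B$-modules. It commutes with direct sums. A free presentation of $N$ gives (ii), and exactness then says that $\Pi(B)$ is flat. For a compact open subgroup $U$ we have $\Pi(B)^U=\Hom_B(M_U\otimes_RB,B)$, which is finitely generated.

Let $B_0$ be the image of $R$ in $B$. It is a bounded local ring. So $\Pi(B_0)$ is flat over $B_0$, with closed fibre $\Pi(\F)$. This fibre is the Pontryagin dual of $M/\fm M$, and is non-zero. Hence $\Pi(B_0)$ is faithfully flat over $B_0$, and $\Pi(B)=\Pi(B_0)\otimes_{B_0}B$ is faithfully flat over $B$. This proves (i).

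If $B$ is a field, it is an algebra over some $A=R/(J,\varpi)$. The dual of $\Pi(B)$ is $B[\![H]\!]\otimes_\Lambda M$. Its graded module is a quotient of $\mathcal L\otimes_AB$, so by Corollary \ref{cor-cd} it has codimension at least $\ell$. On the other hand, the dual of $\cK^\bullet\otimes_RB$ is a free resolution of it of length $\ell$. As the module is non-zero, (iii) follows.
\end{proof}

\section{Global input}

\subsection{Spaces of automorphic forms}\label{sub-forms}

Let $F^+$ be totally real and let $F/F^+$ be a CM extension, unramified at all finite places, in which the places above $p$ split. Let $\mathbf G$ be a unitary group of rank $n$ for $F/F^+$, compact at infinity and quasi-split at all finite places. We take $K=F^+\otimes_\Q\Q_p$ and identify $\mathbf G(K)$ with $G=\GL_n(K)$.

Fix a sufficiently small tame level $U^p=\prod U_v$, hyperspecial at the inert places. Let $S$ be a finite set of split places, containing those above $p$ and those where $U_v$ is not hyperspecial. Choose a place $\tilde v$ of $F$ above each $v\in S$.

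Let $S(U^p,\F)$ be the space of locally constant functions
\[
\mathbf G(F^+)\backslash\mathbf G(\mathbb A_{F^+,f})/U^p\to\F .
\]
It carries commuting actions of $G$ and of the Hecke operators at the split places outside $S$. Let $\rbar:\Gal(\overline F/F)\to\GL_n(\F)$ be attached to a maximal ideal $\fm_{\rbar}$ of the Hecke algebra such that
\[
\pi(\rbar):=S(U^p,\F)[\fm_{\rbar}]\neq0 .
\]

\medskip
\noindent{\bf Assumption I.} We have $p\nmid2n$ and $\zeta_p\notin F$, and the restriction of $\rbar$ to $\Gal(\overline F/F(\zeta_p))$ is absolutely irreducible with adequate image.

\medskip
\noindent{\bf Assumption II.} For each $v\in S$, $\Hom_{\Gal(\overline F_{\tilde v}/F_{\tilde v})}(\rbar,\rbar(1))=0$.

\medskip
By local duality, Assumption II implies that the universal lifting rings $R_v^\square$, for $v\in S$, are power series rings over $\cO$. It is the only condition that we impose at $p$.

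\subsection{The patched module}\label{sub-patched}

We recall the output of patching, from \cite[\S2]{CEGGPS}, in the form of \cite[\S3.2]{BHS} where all places above $p$ have infinite level. It consists of:

$\bullet$ a power series ring $R_\infty$ over $\widehat\bigotimes_{v\in S}R_v^\square$;

$\bullet$ a local map $S_\infty=\cO[\![y_1,\dots,y_q]\!]\to R_\infty$, with $\dim R_\infty-\dim S_\infty=[F^+:\Q]\,n(n+1)/2=\ell$;

$\bullet$ an $R_\infty[\![G_0]\!]$-module $M_\infty$ with a compatible action of $G$, finite projective over $S_\infty[\![G_0]\!]$, such that $M_\infty\otimes_{R_\infty}\F$ is the Pontryagin dual of $\pi(\rbar)$.

For a finite $\cO$-module $V^\circ$ with a continuous action of $G_0$, put $M_\infty(V^\circ)=V^\circ\otimes_{\cO[\![G_0]\!]}M_\infty$. This functor is exact. Suppose that $V^\circ$ is a lattice in an irreducible algebraic representation $V$. Let $J_V\subset R_\infty$ be the ideal of the reduced, $\cO$-flat quotient parametrising lifts which are crystalline at all places above $p$, with the regular Hodge--Tate weights attached to $V$. Classical local-global compatibility shows that $M_\infty(V^\circ)$ is zero or a maximal Cohen--Macaulay module over $R_\infty/J_V$. This is \cite[Lem. 4.18]{CEGGPS}, whose proof is the same for several places.

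\begin{proposition}\label{prop-family}
Under Assumptions I and II, $M_\infty$ is a Sen family over $R=R_\infty$.
\end{proposition}

\begin{proof}
By Assumption II, $R_\infty$ is a power series ring over $\cO$. Since $M_\infty$ is finite free over $S_\infty[\![H]\!]$, it is Cohen--Macaulay over $R_\infty[\![H]\!]$ of projective dimension $\dim R_\infty-\dim S_\infty$ by \cite[Cor. A.29]{GN}. This is condition (a).

Condition (b) is the theorem of Dospinescu, Pa\v sk\=unas and Schraen (\cite[\S1.3]{DPS}; see \cite[Thm. 9.27]{DPS} for patched modules). They construct $\chi:Z(\fg)\to\cO(\fX)$ by evaluating the Harish-Chandra image of $Z$ at the Sen weights, suitably shifted. They show that $Z-\chi(Z)$ kills the $R_\infty$-analytic vectors, whose dual is the module in Definition \ref{def-family}(b), under three hypotheses:
\begin{enumerate}
\item the quotient of $M_\infty$ by some regular sequence is finite projective over $\cO[\![G_0]\!]$;
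\item for each $V$, the quotient of $R_\infty$ acting faithfully on $M_\infty(V^\circ)[1/p]$ is reduced;
\item at the points of that quotient, $\chi$ specialises to the infinitesimal character of $V$.
\end{enumerate}
For (1) take $y_1,\dots,y_q$. By the property recalled above, the quotient in (2) is a union of irreducible components of the reduced ring $R_\infty/J_V$. This gives (2) and (3).
\end{proof}

We now make the ideal $I$ precise, using the following results of \cite[\S\S1.2, 4.8, 8.1]{EG}. For $v|p$, the reduced Emerton--Gee stack $\cX_{v,\rm red}$ is of finite type over $\F$, and equidimensional of dimension $g_v=[F_v^+:\Q_p]\,n(n-1)/2$. The special fibre of each regular crystalline substack is a union of its irreducible components, and every component occurs in this way. The crystalline lifting rings are versal rings of these substacks. Consequently
\[
I:=\bigcap_V\sqrt{(J_V,\varpi)}
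\]
is the intersection of finitely many of its terms, and it defines the pull-back of $\prod_{v|p}\cX_{v,\rm red}$ to $\Spec R_\infty$.

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Each proper ideal $J_V$ has constant weights. Since $I$ contains a finite product of ideals $(J_V,\varpi)$, any algebra in which $I$ is nilpotent is bounded. The theorem follows from Proposition \ref{prop-family} and Theorem \ref{thm-local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-density}]
The unit ball of $\Pi_y$ is $\varprojlim_i\Pi(k[\![t]\!]/t^i)$, and the smooth vectors in it form $\Pi(k[\![t]\!])$.

Assume (a). By Theorem \ref{thm-main}(ii), $\Pi(k[\![t]\!]/t^i)=\Pi(k[\![t]\!])/t^i$. So the unit ball is the $t$-adic completion of $\Pi(k[\![t]\!])$, and both have reduction $\pi(\rbar)\otimes_\F k$. This gives (c) and the last assertion. Clearly (c) implies (b).

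Assume (b). Then $\ker y$ lies in the support of $(M_\infty)_U/\varpi$ for some open normal subgroup $U$ of $G_0$. This module is a successive extension of modules $M_\infty(\sigma)$, with $\sigma$ an irreducible $\F$-representation of $G_0$. Each $\sigma$ is a constituent of some $V^\circ/\varpi$ with $V$ algebraic. So $M_\infty(\sigma)$ is killed by $(J_V,\varpi)$, and (a) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-hartogs}]
As $A$ is normal, $\Gamma(\mathcal U,\cO_{\Spec A})=A$. As $\Pi(A)$ is flat,
\[
\Gamma(\mathcal U,\mathcal P)=\Gamma(\mathcal U,\cO_{\Spec A})\otimes_A\Pi(A)=\Pi(A).
\]
Finally $\Pi(A)\otimes_Ak=\Pi(k)=\pi(\rbar)\otimes_\F k$ by Theorem \ref{thm-main}(ii).
\end{proof}

\begin{remark}\label{rem-reducible}
We spell out what the corollaries say in terms of the geometry of \cite{EG}. The versal map $\Spec R_\infty/I\to\prod_{v|p}\cX_{v,\rm red}$ is flat. A dense open subset of each $\cX_{v,\rm red}$ consists of objects which are geometrically successive extensions of objects of rank one. The point $y$ in Corollary \ref{cor-density} can be chosen above these open sets. Thus $\pi(\rbar)$ is always a degeneration of an admissible smooth representation whose parameter is upper triangular.

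The absolutely irreducible objects of $\cX_{v,\rm red}$ fall into finitely many families of unramified twists, which have codimension $g_v$. Suppose that $g_v\geq2$ for all $v|p$, that is, $n\geq2$ and no factor of $G$ is $\GL_2(\Q_p)$. In Corollary \ref{cor-hartogs} we may then take for $A$ the normalisation of a component of $R_\infty/I$, and for $\mathcal U$ an open set on which the parameter is geometrically reducible at every place above $p$.
\end{remark}

\end{document}
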